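\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\ind}{\mathds{1}}
\newcommand{\e}{\epsilon}

\begin{document}
\title[The critical exponent of the unbounded excursion component]{The critical exponent of the unbounded excursion component of a strongly correlated Gaussian field}
\author{Claude}
\date{Autonomous unpublished manuscript}
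\begin{abstract}
Let $f$ be a planar Gaussian field whose covariance decays like $|x|^{-\alpha}$, such as a Cauchy field. For all sufficiently small $\alpha>0$ we prove that the density of the unbounded component of $\{f\geq\ell\}$ is $|\ell|^{\beta+o(1)}$ as $\ell$ increases to the critical level $0$. The exponent $\beta$ depends on the field only through $\alpha$, and $1-\beta$ is positive and of order $\sqrt\alpha$. The critical one-arm exponent exists and equals $\alpha\beta/2$. These values differ from those of Bernoulli percolation and from those of the free field on metric graphs, both of which had been conjectured for this model. The correction of order $\sqrt\alpha$ comes from the height gap of the two-dimensional free field.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Background and motivation}
Let $f$ be a continuous, stationary Gaussian field on $\R^2$. We write $\{f\geq\ell\}_\infty$ for the union of the unbounded components of $\{f\geq\ell\}$ and
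\[
\theta(\ell):=\P\big(0\in\{f\geq\ell\}_\infty\big)
\]
for its density. Under mild conditions the critical level is zero \cite{mv20,mrv23}. For fields with rapidly decaying correlations, McAuley \cite{mca24} showed that the proportion of a large box covered by $\{f\geq\ell\}_\infty$ has Gaussian fluctuations around $\theta(\ell)$; see \cite{mca26,clsx26} for quantitative versions. He also asked how the geometry of this set depends on the law of $f$, drew attention to fields with power-law correlations, and called for rigorous results on universality.

At a fixed level, $\theta(\ell)$ depends on every detail of the field. Universality is expected as $\ell\uparrow0$. Suppose that the covariance of $f$ decays like $|x|^{-\alpha}$.
\begin{question}\label{q:1}
Is there an exponent $\beta$, depending only on $\alpha$, such that $\theta(\ell)=|\ell|^{\beta+o(1)}$?
\end{question}
\begin{question}\label{q:2}
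How does $\beta$ vary with $\alpha$?
\end{question}
The same questions arise for the one-arm exponent $\eta$, which describes the probability that $\{f\geq0\}$ connects the origin to distance $R$. For site percolation on the triangular lattice, $\beta=5/36$ and $\eta=5/48$ \cite{sw01}. Physicists expect these values when $\alpha>3/2$, and a new universality class for each $\alpha<3/2$ \cite{wei84}. In the latter range, two incompatible answers have been proposed.
\begin{enumerate}
\item \underline{Bernoulli values}\\
Isichenko and Kalda \cite{ik91} predicted that $\beta$ does not depend on $\alpha$, and Kalda \cite{kal02} argued that the cluster dimension $2-\eta$ remains $91/48$. Some simulations point the other way; see \cite{jgrs20} and the references there.
\item \underline{Metric graph values}\\
The free field on certain transient metric graphs is integrable, with $\beta=1$ and $\eta=\alpha/2$ \cite{dw20,dpr23}. These values have been put forward for a wider long-range class \cite{cdpr24}. For smooth planar fields, Muirhead \cite[Section~1.4]{mui24} conjectured that $\eta\leq\alpha/2$, with equality when $\alpha$ is small.
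\end{enumerate}
The closest rigorous results are in \cite{mui24}. For a class of planar fields with $\alpha\le1$ they give $\beta\leq1/\alpha$ and $\eta\leq1/2$, provided that the exponents exist. The existence of $\beta$ is described there as wide open. We answer both questions for small $\alpha$ and find that neither proposal is correct.

\subsection{Statement of main results}
Let $f$ be a centred stationary Gaussian field on $\R^2$ with covariance function $K$.
\begin{assumption}\label{a:main}\leavevmode
\begin{enumerate}
\item (Smoothness) $K\in C^2$.
\item (Symmetry) $K$ is invariant under the symmetries of the square.
\item (Positivity) $K>0$.
\item (Decay) $K(x)=A|x|^{-\alpha}+O(|x|^{-2})$ as $|x|\to\infty$, for some $A>0$.
\end{enumerate}
\end{assumption}
\begin{example}
The Cauchy field, with $K(x)=(1+|x|^2)^{-\alpha/2}$, satisfies Assumption~\ref{a:main}. So does its sum with an independent Bargmann--Fock field.
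\end{example}
Our first result answers Question~\ref{q:1}. We write $B(R)$ for the closed ball of radius $R$ about the origin.
\begin{theorem}\label{t:exist}
There is $\alpha_*>0$ such that for each $\alpha\in(0,\alpha_*)$ there exists $\beta(\alpha)$ with the following property. For every field satisfying Assumption~\ref{a:main},
\begin{align*}
\theta(\ell)&=|\ell|^{\beta(\alpha)+o(1)}&&\text{as }\ell\uparrow0,\\
\P\big(\{f\geq0\}\text{ connects }0\text{ to }\partial B(R)\big)&=R^{-\alpha\beta(\alpha)/2+o(1)}&&\text{as }R\to\infty.
\end{align*}
\end{theorem}
The second answers Question~\ref{q:2}.
\begin{theorem}\label{t:value}
There are $c,C>0$ such that, for all sufficiently small $\alpha>0$,
\[
1-C\sqrt\alpha\leq\beta(\alpha)\leq1-c\sqrt\alpha.
\]
\end{theorem}
Thus $\beta$ is not constant, it lies strictly between $5/36$ and $1$ for small $\alpha$, and $\alpha/2-\eta$ is of order $\alpha^{3/2}$. In this range the inequality in Muirhead's conjecture is true and the equality is false.

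\subsection{Outline of the proof}\leavevmode

\medskip\underline{A diffusion above a wall:} Average $f$ over $B(r)$ and multiply by $r^{\alpha/2}$. Suitably normalised, and viewed as a function of $\log(1/r)$, this resembles an Ornstein--Uhlenbeck process $X$ with unit diffusivity and drift $-\alpha X/2$. A positive path crosses scale $r$ easily if $X\gg1$ and is blocked if $X\ll-1$. So the one-arm event should behave like the survival of $X$ above a wall at some height $-w$ of order one. The rate of decay for survival is $\frac\alpha2(1-w\sqrt{2\alpha/\pi}+\dots)$. We make this picture rigorous in Section~\ref{s:value} using sub- and supersolutions. The main difficulty is the sign of $w$.

\medskip\underline{Locating the wall:} Over a bounded number of scales, and for small $\alpha$, our field is close to a two-dimensional free field. For the \emph{discrete} free field, the Markov property shows that $w>0$, because a positive cluster is bordered by values that are negative by a definite amount (Section~\ref{s:gap}). Our fields have no Markov property, and the scales that matter exceed $e^{1/\alpha}$. We therefore need to know that $w$ is insensitive to the microscopic structure of the field.

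\medskip\underline{Removing microscopic noise:} We change the field in one $\e$-box at a time. Only boxes with four nodal arms matter, and we show that their expected number is a very small power of $1/\e$ (Section~\ref{s:arms}). The changes made by these boxes then cancel. Outside a relative proportion $\e^{\gamma_1}$ of cases, some annulus around the box contains a `pattern'. A pattern allows us to reverse the sign of the field inside it, which reverses the effect of the change. The exponent $\gamma_1$ does not depend on $\alpha$, so the cancellation wins when $\alpha$ is small (Sections~\ref{s:noise} and~\ref{s:pattern}). The same comparison gives the existence of $\beta$ (Section~\ref{s:exist}).

\subsection{Discussion}\leavevmode

\medskip\underline{Related work:} Several ingredients are borrowed. The OSSS inequality \cite{osss05} was applied to nodal sets in \cite{mv20} and to multi-scale decompositions in \cite{mui24}. Studying a crossing through its threshold level follows \cite{riv21}. Our count of four-arm boxes adapts an idea of Aizenman, Kesten and Newman \cite{akn87}. Approaching universality through a cancellation at pivotal points was proposed by Beffara \cite{bef08}, and is related to the couplings in \cite{gps13}. Our use of patterns is modelled on Kesten's pattern theorem \cite{kes63}, and the relation between $\beta$ and $\eta$ is of the type found in \cite{kes87}. The Cameron--Martin bound at the correlation length appears in \cite{ms22}. The height gap is due to Schramm and Sheffield \cite{ss09}, and its use in an exploration argument is close to \cite{dw20}.

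\medskip\underline{What is not proved:} Our value of $\alpha_*$ is not explicit, and we say nothing about larger $\alpha$. We also do not identify the constant in Theorem~\ref{t:value}. The height gap of \cite{ss09} corresponds to $w=\pi/2$, so the heuristic above suggests the following.
\begin{question}
Is $\beta(\alpha)=1-\sqrt{\pi\alpha/2}+o(\sqrt\alpha)$ as $\alpha\to0$?
\end{question}

\section{A multi-scale model}\label{s:model}
We write $B(x,r)$ for a closed ball and $A(x;a,b)$ for a closed annulus, omitting the centre when it is the origin. A \emph{circuit} in an annulus is a closed curve separating its boundary circles. We let $\Arm(a,b)$ be the set of functions that are positive along some path crossing $A(a,b)$, or all functions if $a\geq b$.

We use two small absolute constants. The first, $\kappa\leq1/10$, is fixed in Section~\ref{s:noise}. The second, $\alpha_0$, is small in terms of $\kappa$. Below, $\alpha\in[0,\alpha_0]$ and $\e>0$ is small in terms of $\kappa$ and $\alpha_0$. Unless we say otherwise, \emph{constants $c,C$ do not depend on $\alpha$, $\kappa$ or $\e$}. We also fix a large power of two $L\geq128$.

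\subsection{Layers, bumps and noise}
Let $\chi=\chi_0*\chi_0$, where $\chi_0\geq0$ is a non-zero radial Gevrey function supported in $B(1/2)$ with $|\hat\chi_0(\xi)|\leq Ce^{-|\xi|^{2/3}}$. Multiply $\chi$ by the stable density with Fourier transform $e^{-|\xi|^{1/2}}$, and normalise to obtain a probability density $k$. It is smooth, radial and supported in $B(1)$. Since $\hat\chi\geq0$ and $|\cdot|^{1/2}$ is subadditive,
\begin{equation}\label{e:khat}
ce^{-|\xi|^{1/2}}\leq\hat k(\xi)\leq Ce^{-|\xi|^{1/2}}.
\end{equation}
Put $k_t=t^{-2}k(\cdot/t)$ and $\sigma_r=r^{-\alpha/2}$. Let $W$ be a white noise on $\R^2\times(0,\infty)$ and define
\[
\Phi_{a,b}(x):=\int_{a<t\leq b}t^{(1-\alpha)/2}k_t(x-y)\,W(dy,dt).
\]
This field has covariance $K_{a,b}(x)=\int_a^bt^{-1-\alpha}(k*k)(x/t)\,dt\geq0$. Its spectral density $\rho_{a,b}$ is a constant times $\int_a^bt^{1-\alpha}\hat k(t\xi)^2dt$. The fields $\Phi_{ra,rb}(r\,\cdot)$ and $\sigma_r\Phi_{a,b}$ have the same law. If $\alpha>0$ then $K_{a,\infty}(x)\leq A_\alpha|x|^{-\alpha}$ for a constant $A_\alpha$, with equality when $|x|\geq2a$.

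Let $\psi$ be bounded and supported in a ball of radius $Cr$. There is a function $w$, supported in $\operatorname{supp}\psi\times(r/2,r]$ and with $\|w\|_2\leq C\|\psi\|_\infty$, such that replacing $W$ by $W+w$ adds
\[
\sigma_r\,\frac2r\int_{r/2}^rk_t*\psi\,dt
\]
to the field. We call this function the \emph{bump} of $\psi$ at scale $r$, and $\langle W,w\rangle/\|w\|_2$ its \emph{coordinate}. By the Cameron--Martin theorem, the law of $W+w$ has density $\exp(\langle W,w\rangle-\|w\|_2^2/2)$.

A bump can be constant on any given ball of radius $Cr$, which has two consequences. First, on such a ball,
\begin{equation}\label{e:tv}
\text{adding a constant $\ell$ changes the law by at most $C|\ell|/\sigma_r$ in total variation.}
\end{equation}
So a uniformly small perturbation is unlikely to alter an increasing event. Second, by Sard's theorem, any given level set is almost surely a smooth curve transversal to any given circle or segment. We use this without further comment.

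A \emph{noise at scale $\e$} is a field $g=\sum_{z\in\e\Z^2}g_z$, independent of $W|_{t>\e}$, with these properties:
\begin{enumerate}
\item the $g_z$ are independent, smooth, centred Gaussian fields supported in $B(z,3\e)$, and their derivatives of order $j\leq2$ have variance at most $\e^{-3\alpha_0-5j}$;
\item the covariance of $g$ is at least $-1$ everywhere;
\item the law of $g$ is invariant under the symmetries of $\delta\Z^2$ for some $\delta\leq\e^2$.
\end{enumerate}
Examples are $0$ and $\Phi_{\e',\e}$ with $\e'\in[\e^2,\e]$. Our model is $\Phi_{\e,R}+g$ with $R\in[1,\infty]$, where $R<\infty$ if $\alpha=0$. We write $f_{\leq r}:=\Phi_{\e,r}+g$.

We also need \emph{hybrids} $\sum_z(g_z+\omega_zg_z')$. Here $g$ is a noise, $g'$ is an independent noise multiplied by at most $\e^{2\alpha_0}$, and the $\omega_z$ are independent Bernoulli variables. By Dudley's bound and Gaussian concentration, $\sum_z|g'_z|$ exceeds $M\geq1$ somewhere on a given ball of bounded radius with probability at most $e^{-M^2}$.

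\subsection{The coarse field}
Let $I(x,r)$ be the randomness consisting of $W$ on $B(x,40r)\times(0,r]$ and the terms of the noise indexed by $z\in B(x,40r)$. Let $\F(x,r)$ be generated by everything else. On $B(x,36r)$, the field $f_{\leq r}$ is independent of $\F(x,r)$ and $\Phi_{r,R}$ is measurable with respect to it. We set
\[
Y(x,r):=\frac r{\sigma_r}\sup_{B(x,40r)}|\nabla\Phi_{r,R}|.
\]
A stronger seminorm will also be needed. For $s\geq2t$, \eqref{e:khat} gives $k_s=k_t*q_{s,t}$ with $\|\nabla^jq_{s,t}\|_2\leq C_js^{-1-j}$. For $t\in(r/4,r/2]$, define
\[
\Psi_t:=\int s^{(1-\alpha)/2}q_{s,t}(\cdot-y)\,W(dy,ds),
\]
where the integral is over the \emph{cone} $\{r<s\leq R,\ |y-x|\leq s+40r\}$. Then $k_t*\Psi_t=\Phi_{r,R}$ on $B(x,40r)$. Let $Y^*(x,r)$ be the root mean square, over $t\in(r/4,r/2]$, of $r\sigma_r^{-1}\sup_{B(x,41r)}|\nabla\Psi_t|$. Clearly $Y\leq Y^*$.

\begin{lemma}\label{l:scales}
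Let $r_j=L^jr_0$ with $\e\leq r_0$ and $r_n\leq R$. For $1\leq j\leq n$ let $\G_j\in\F(x,r_{j-1})$ satisfy $\P(\G_j\,|\,\F(x,r_j))\geq p$ on $\{Y^*(x,r_j)\leq M\}$. Then the number $N$ of these events that occur satisfies
\[
\P(N=0)\leq(Ce^{-M/2})^n+(1-p)^{n/2},\qquad\P(N\leq n/4)\leq(Ce^{-M/2})^n+(4(1-p))^{n/4}.
\]
\end{lemma}
\begin{proof}
Split $W$ into the layers $(r_i,r_{i+1}]$, the last being $(r_n,R]$. By Sobolev embedding, layer $i\geq j$ contributes at most $CL^{j-i}$ to the mean of $Y^*(x,r_j)$. Hence $\sum_jY^*(x,r_j)$ is bounded by a sum of $n$ independent Gaussian seminorms with bounded means. These have bounded exponential moments. So, outside an event of probability $(Ce^{-M/2})^n$, the set $J=\{j:Y^*(x,r_j)\leq M\}$ has at least $n/2$ elements.

For $\lambda\in(0,1)$, successive conditioning shows that $\prod_{j\in J}\lambda^{\ind_{\G_j}}/(1-p+p\lambda)$ has mean at most one. Apply Markov's inequality with $\lambda\to0$ and with $\lambda=1-p$.
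\end{proof}

\subsection{Approximating a given field}
\begin{lemma}\label{l:couple}
Let $\e=R^{-1/2}$ and $R_1\in\{R,\infty\}$. Let $F$ be a stationary Gaussian field with the symmetries of the square and spectral density $\rho=\rho_{1,R_1}+\hat D$, where
\[
\int|\xi|\rho(\xi)\,d\xi+\|\hat D\|_2+\sup_h|h|^{-1/2}\|\hat D(\cdot+h)-\hat D\|_2\leq C_F.
\]
Suppose that the covariance of $F$ is at least $K_{\sqrt R,R_1}-\frac12R^{-\alpha}$. If $R$ is large in terms of $C_F$, there is a stationary noise $g$ at scale $\e$ and a coupling in which
\[
\sup_{B(4)}\big|R^{\alpha/2}F(R\,\cdot)-\Phi_{\e,R_1/R}-g\big|
\]
has $L^2$ norm at most $\e^{1/100}$.
\end{lemma}
\begin{proof}
Constants here depend on $C_F$. Put $t=R^{1/16}$ and $\tau=(\rho-\rho_{t,R_1})_+\ind_{|\xi|\leq t}$. The function $\rho-\rho_{t,R_1}$ is at least $\hat D$ and at least $-\rho_{t,R_1}$. Use the first bound for $|\xi|\leq t^{-1/2}$ and the second elsewhere. Since $\int|\xi|^2\rho_{t,R_1}\leq Ct^{-2}$, we obtain $\|\rho-\rho_{t,R_1}-\tau\|_1\leq Ct^{-1/2}$.

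By Plancherel's theorem, $\rho_{1,t}$ satisfies the same continuity bound as $\hat D$ with constant $Ct^2$. The Cauchy--Schwarz inequality then gives
\[
\|\tau(\cdot+h)-\tau\|_1\leq Ct^3|h|^{1/2}+C/t.
\]
Let $\hat q$ be the convolution of $\sqrt\tau$ with the probability density proportional to $\hat\chi(t^8\cdot)$. Then $q$ is supported in $B(t^8)$. As $|\sqrt u-\sqrt v|^2\leq|u-v|$, we have $\|\hat q-\sqrt\tau\|_2^2\leq C/t$.

Let $W'$ be an independent planar white noise, normalised so that $q*W'$ has spectral density $\hat q^2$. The spectral density of $F'=\Phi_{t,R_1}+q*W'$ is within $Ct^{-1/2}\log t$ of $\rho$ in $L^1$. If $F$ and $F'$ are generated from one white noise in frequency space, this also bounds the variance of $F-F'$. Dudley's bound gives the required uniform estimate.

Take $g$ to be the rescaling of $\Phi_{t,t^8}+q*W'$, divided into terms according to the location of the white noise. Its covariance is at least $-1$ by our last hypothesis. The variance bounds hold because $\tau$ is supported in $B(t)$ and $\int\tau\leq C\log t$.
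\end{proof}

\section{Nodal arms and the near-critical window}\label{s:arms}
For an axis-parallel rectangle $Q$ and a continuous function $F$, let $T(Q,F)=\sup_\Gamma\min_\Gamma F$, where $\Gamma$ runs over the paths crossing $Q$ in the long direction. We use the following form of the Russo--Seymour--Welsh theorem.
\begin{theorem}[\cite{kst23}]\label{t:rsw}
For each $\lambda\geq1$ there is $c_\lambda>0$ with the following property. Let $F$ be a continuous centred Gaussian field with non-negative covariance, whose law is invariant under the symmetries of $\delta\Z^2$. Then $\P(T(Q,F)\geq0)\geq c_\lambda$ whenever $Q$ has aspect ratio at most $\lambda$ and sides at least $100\delta$.
\end{theorem}
Indeed, $F$ is positively associated \cite{pit82}, and duality shows that squares centred at lattice points are crossed with probability at least $1/2$. One then applies \cite[Theorem~1]{kst23} on a fine grid. For stationary $F$ this is the theorem as stated there. For the one periodic field in Section~\ref{s:gap}, and its multiples, we use the extension to other lattices with the same symmetries given in \cite[Comment~1]{kst23}.

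Let $g$ be a noise and $2\e\leq r\leq1$. Adding an independent standard Gaussian constant to $f_{\leq r}$ makes its covariance non-negative. Theorem~\ref{t:rsw} and positive association therefore give, with probability at least $c$, a circuit in $A(x;4r,8r)$ on which $f_{\leq r}\geq-C$. Adding a bump, we obtain for every $M$
\begin{equation}\label{e:circuit}
\P\big(f_{\leq r}>M\sigma_r\text{ on some circuit in }A(x;4r,8r)\big)\geq c_M>0.
\end{equation}

\begin{lemma}\label{l:two}
There is $\eta_0\in(0,1)$ such that, for $\e\leq a\leq b\leq10r\leq10$ and any $\ell$, the set $\{f_{\leq r}=\ell\}$ crosses $A(x;a,b)$ with probability at most $C(a/b)^{\eta_0}$.
\end{lemma}
\begin{proof}
Take $r_j=L^ja$. Let $\G_j$ be the event that $f_{\leq r}\neq\ell$ on some circuit in $A(x;4r_j,8r_j)$. If $Y^*(x,r_j)\leq M$, then on this annulus $\Phi_{r_j,r}-\ell$ is everywhere at least $-8M\sigma_{r_j}$ or everywhere at most $8M\sigma_{r_j}$. By \eqref{e:circuit} and sign symmetry, Lemma~\ref{l:scales} applies with $p=c_{8M}$. Take $M$ to be a large constant.
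\end{proof}

\begin{proposition}\label{p:window}
Let $g$ be a noise or a hybrid, let $\e^{1-\kappa}\leq r\leq1$, and let $Q$ have sides $r$ and $3r$. Then $\P(T(Q,\pm f_{\leq r})<-M\sigma_r)\leq Ce^{-cM}$ for all $M>0$.
\end{proposition}
\begin{proof}
By the uniform bound on $\sum_z|g_z'|$, we may assume that $g$ is a noise. Write $T=T(Q,f_{\leq r})$. Split $f_{\leq r}$ into independent blocks. These are the $g_z$, which have scale $\e$, and, for each $s=2^{-i}r>\e$, the contributions of $W$ on the squares of $s\Z^2$ times $(\max\{s/2,\e\},s]$. Finitely many blocks affect $Q$.

Fix $\ell$, and draw uniformly random vertical and horizontal segments across $Q$. Reveal the blocks needed to know the field on this cross and along each component of $\{f_{\leq r}=\ell\}\cap Q$ that meets it. Any other component lies in one quadrant, and a crossing can bypass the piece it cuts off by following it. So the event $\{T>\ell\}$ is determined. By Lemma~\ref{l:two}, a block $i$ of scale $s$ is revealed with probability at most $\delta_i:=C(s/r)^{\eta_0}$. The OSSS inequality \cite{osss05} states that
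\[
\Var(\ind_{T>\ell})\leq\sum_i\delta_i\,\P(\ind_{T>\ell}\neq\ind_{T_i>\ell}),
\]
where $T_i$ is the threshold after resampling block $i$. Let $\varphi(\ell)=-e^{-b\ell/\sigma_r}$, and let $T'$ be an independent copy of $T$. Integrating against $\varphi'(\ell)\,d\ell$ gives
\begin{equation}\label{e:osss}
\tfrac12\E|\varphi(T)-\varphi(T')|\leq\sum_i\delta_i\,\E|\varphi(T)-\varphi(T_i)|.
\end{equation}

To bound the right side, first replace $T$ by its analogue on a fine grid. It is then the value of the field at an almost surely unique point $S$. Interpolate between block $F_i$ and its copy by $F_i\cos u+F_i'\sin u$. The derivative in $u$ is independent of the interpolated field, so
\[
\E|\varphi(T)-\varphi(T_i)|\leq Cv_i\,\E[\varphi'(T);\,S\in\operatorname{supp}F_i],
\]
where $v_i$ is the largest standard deviation of $F_i$. At each scale the supports have bounded overlap. Summing, and refining the grid, we bound the right side of \eqref{e:osss} by
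\[
C\,\E[\varphi'(T)]\Big(\sum_s\sigma_s(s/r)^{\eta_0}+\e^{-3\alpha_0/2}(\e/r)^{\eta_0}\Big)\leq Cb\,\E|\varphi(T)|,
\]
provided that $\alpha_0\leq\kappa\eta_0/2$. By Theorem~\ref{t:rsw}, $\P(T'\geq-C)\geq c$. Hence the left side of \eqref{e:osss} is at least $c(\E|\varphi(T)|-e^{Cb})$. For a small constant $b$ it follows that $\E|\varphi(T)|\leq C$.
\end{proof}

Let $Z(x;a,b)$ be the number of components of $\{f=0\}\cap A(x;a,b)$ that meet both boundary circles. We call these \emph{crossing arcs}.

\begin{proposition}\label{p:four}
Let $g$ be a noise or a hybrid and $\e^{0.55}\leq b\leq1$. Let $f=f_{\leq r}+u$, where $r\geq b$ and $u$ is a smooth deterministic function with $|\nabla u|\leq\sigma_b/b$. Then
\begin{enumerate}
\item $\E Z(x;b,2b)\leq C$;
\item for $\e^{1-\kappa}\leq a\leq b/4$ and $\nu\in[\alpha_0,1)$,
\[
\sum_{z\in a\Z^2\cap B(x,b)}\P\big(Z(z;3a,b)\geq4\big)\leq C_\nu(b/a)^{3\nu}.
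\]
\end{enumerate}
\end{proposition}
\begin{proof}
Consider a dyadic square $\square$ meeting $B(x,b/4)$, with corner $z$ and side $s\in[\e^{1-\kappa},b/1000]$. Let $\phi_z$ be the bump of $\ind_{B(z,9s)}$ at scale $s$, with coordinate $\xi_z$. We call $\square$ \emph{good} if
\begin{itemize}
\item $f-f_{\leq s}$ varies by at most $M\sigma_s$ on $B(z,10s)$;
\item $A(z;4s,8s)$ contains a circuit on which $f_{\leq s}>-M\sigma_s$ and one on which $f_{\leq s}<M\sigma_s$;
\item $|\xi_z|\leq M$.
\end{itemize}
By Proposition~\ref{p:window} and Lemma~\ref{l:scales}, for every $N$ we can choose $M$ so that, for each point $y$,
\begin{equation}\label{e:nogood}
\P(y\text{ lies in no good square with side in }[s,s'])\leq C_N(s/s')^N.
\end{equation}
Let $2m_\square$ be the number of nodal arcs joining $\partial B(z,4s)$ to $\partial B(x,2b)$. We claim that, summing over the squares of side $s$,
\begin{equation}\label{e:akn}
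\sum_\square\E\big[(m_\square-1)_+;\,\square\text{ good}\big]\leq C_M(b/s)^{\alpha/2}\big(1+\E Z(x;b,2b)\big).
\end{equation}

To see this, let $H(f)$ count the components of $\{f>0\}\cap B(x,2b)$ that contain a crossing of $A(x;b,2b)$. Then $H\leq1+Z(x;b,2b)$, and $H$ cannot increase when $f$ is increased inside $B(x,b)$.

Suppose that $\square$ is good and $m_\square\geq1$. Neither circuit blocks the nodal arcs, so $|f-f_{\leq s}|\leq2M\sigma_s$ on $B(z,10s)$. Hence $f+4M\phi_z$ has a positive circuit, which joins the $m_\square$ positive arms. Likewise $f-4M\phi_z$ has a negative circuit, which together with the negative arms separates them. Thus $H(f-4M\phi_z)-H(f+4M\phi_z)\geq m_\square-1$. As $H$ is a non-increasing function of $\xi_z$, Gaussian integration by parts gives
\[
\E\big[(m_\square-1)_+;\,\square\text{ good}\big]\leq-C_M\,\partial_t\,\E[H(f+t\phi_z)]\big|_{t=0}.
\]
By the Cameron--Martin formula this derivative is linear in the direction, and it is non-positive in non-negative directions. Moreover $\sum_z\phi_z\leq C(b/s)^{\alpha/2}\phi$, where $\phi$ is the bump of $\ind_{B(x,3b/4)}$ at scale $b/8$. The coordinate $\xi$ of $\phi$ is independent of $Z(x;b,2b)$. So the derivative in direction $\phi$ has size at most $C\E[H|\xi|]\leq C(1+\E Z(x;b,2b))$. This proves \eqref{e:akn}.

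\medskip\underline{Proof of (1):} Let $b\geq\e^{2/3}$ and let $a=\lambda b$ be dyadic, with $\lambda$ a small constant. Let $\Omega$ be the event that the good squares with side in $[\e^{9/10},a]$ cover $B(x,b/4)$. On $\Omega$, every crossing arc of $A(x;b/8,2b)$ meets each circle of radius between $b/7$ and $b/5$ in a maximal such square. Averaging over the radius gives
\[
Z(x;b/8,2b)\leq C\sum_{\square\text{ maximal}}\frac{s_\square}b\big(1+(m_\square-1)_+\big).
\]
By \eqref{e:nogood} and \eqref{e:akn}, the mean of the right side is at most $C/\lambda+C\lambda^{1/2}(1+\E Z(x;b,2b))$.

Off $\Omega$, we bound $Z$ by the number of zeros on one circle. Take a bump at scale $b$ that is constant on $B(x,b)$. Its coordinate affects neither $\Omega$ nor $\nabla f$ on this ball. Averaging over it bounds the number of zeros by $C\int|\nabla f|$, taken along the circle. So the contribution of $\Omega^c$ is at most $\e^{-C}\P(\Omega^c)^{1/2}$, which is at most one if $N$ is a large constant. The same argument shows that $S(b):=\sup_x\E Z(x;b,2b)\leq\e^{-C}$.

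Now cover $\partial B(x,3b/2)$ by boundedly many balls of radius $b/64$ and apply the above with $b/8$ in place of $b$. This gives $S(b)\leq C/\lambda+C\lambda^{1/2}S(b/8)$. For $b\geq\e^{0.6}$ we can iterate $c\log(1/\e)$ times. If $\lambda$ is small enough, we obtain $S(b)\leq C$.

\medskip\underline{Proof of (2):} By covering and changing $b$ by a constant factor, it suffices to count the points $z\in a\Z^2\cap B(x,b/4)$ with four nodal arcs from $B(z,3a)$ to $\partial B(x,2b)$. We may assume that $b/a$ is large. Take $N=2/\nu$ in \eqref{e:nogood}. The expected number of points in no good square with side in $[2a,a(b/a)^\nu]$ is at most $C_\nu$. Every other point that we count lies in such a square with $m_\square\geq2$, and each square contains at most $C(b/a)^{2\nu}$ points. Apply \eqref{e:akn} and part (1).
\end{proof}

\section{Stability under microscopic noise}\label{s:noise}
\begin{proposition}\label{p:stable}
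There is $\gamma>0$ such that the following holds for $R\in\{1,\infty\}$. Let each of $g,g'$ be a noise at scale $\e$, or $\Phi_{\e',\e}$ for some $\e'\in(0,\e]$. Let $0<a<b\leq1$, and let $\Xi\geq0$ be measurable with respect to $W|_{t>\e^{1/4}}$. Then, for $\e\leq\e_0$,
\[
\E\big[\Xi;\,\Phi_{\e,R}+g+\ell\in\Arm(a,b)\big]\leq\E\big[\Xi;\,\Phi_{\e,R}+g'+\ell\in\Arm(a+\e^\gamma,b-\e^\gamma)\big]+\e^\gamma\|\Xi\|_2.
\]
Here $\e_0$ depends only on an upper bound for $|\ell|$ and, when $R=\infty$, on $\alpha$.
\end{proposition}

\subsection{Reduction to one box}
It suffices to treat noises. The other case follows by applying the result at scales $\e,\e^2,\e^4,\dots$ and decreasing $\gamma$.

We first remove the boundary. Let $d=\e^{\kappa/4}$, let $\psi$ be the indicator of $B(a+2d)\cup A(b-2d,3)$, and let $h=\e^{-2\alpha_0}k_d*\psi+\ell$. Let $F(f)$ be the indicator that $\{f+h>0\}$ connects $0$ to $\partial B(2)$. For every field considered below, $|f+\ell|<\e^{-2\alpha_0}$ on $B(3)$ outside an event of probability $\e^{10}$. When this bound holds,
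\[
f+\ell\in\Arm(a,b)\ \Longrightarrow\ F(f)=1\ \Longrightarrow\ f+\ell\in\Arm(a+3d,b-3d).
\]
So it is enough to prove that, for every noise $g$ and every weight with $|\Xi|\leq1$,
\begin{equation}\label{e:goal}
\big|\E[\Xi F(\Phi_{\e,R}+g)]-\E[\Xi F(\Phi_{\e,R})]\big|\leq\e^\kappa.
\end{equation}
Indeed, the conditional expectations of the two indicators given $W|_{t>\e^{1/4}}$ are then within $\e^\kappa$ in $L^1$, and so within $\e^{\kappa/2}$ in $L^2$.

We pass from $0$ to $g$ in $\lceil\e^{-4\alpha_0}\rceil$ steps, each adding an independent copy $g'$ of a small multiple of $g$. Within a step we use the hybrid with $\P(\omega_z=1)=p$, and let $p$ run from $0$ to $1$. The derivative of $\E[\Xi F]$ in $p$ is $\sum_z\E G_z$, where
\[
G_z:=\Xi\cdot\big(F(f^1)-F(f^0)\big)
\]
and $f^i$ is the field with $\omega_z=i$. Put $b_*=\e^\kappa$. If $z$ is within $2b_*$ of $0$ or of $\partial B(2)$, then $G_z=0$ on the event above. Points further outside $B(2)$ play no role. For the remaining $z$, we have $G_z=0$ unless
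\[
\A_z:=\{Z(z;3\e,b_*)\geq4\}
\]
occurs. From now on, nodal arcs are those of $f+h$.

\begin{lemma}\label{l:cancel}
There is $\gamma_1\in(0,1)$, independent of $\kappa$, such that $|\E G_z|\leq\e^{\gamma_1}\P(\A_z)+\e^3$ for these $z$.
\end{lemma}
\begin{proof}[Proof of Proposition~\ref{p:stable}]
We have $|\nabla h|\leq1/b_*$. Proposition~\ref{p:four} with $a=\e^{1-\kappa}$ and $\nu=\kappa$ gives $\sum_z\P(\A_z)\leq C_\kappa\e^{-7\kappa}$. So the left side of \eqref{e:goal} is at most $C_\kappa\e^{-4\alpha_0}(\e^{\gamma_1-7\kappa}+\e)$. Now fix $\kappa=\gamma_1/10$ and take $\alpha_0\leq\kappa/4$.
\end{proof}

\subsection{Sign reversal}
Translate so that $z=0$, and drop $z$ from the notation. Absorb $h$ into $f$. Add $\e^{-2\alpha_0}q_{d,t}*\psi+\ell$ to $\Psi_t$, so that $k_t*\Psi_t$ is still the coarse part $u:=f-f_{\leq r}$ on $B(40r)$. The added function has gradient at most $C\e^{-2\alpha_0}d^{-2}\leq1/b_*$.

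Take scales $r_j=L^jr_0$ in $[\e^{1/2},\e^{1/4}]$, for $1\leq j\leq n$ with $n\geq c\log(1/\e)$. For $r=r_j$ define
\[
w(y,t):=\frac4r\,t^{-(1-\alpha)/2}\,\Psi_t(y)\,\ind_{|y|\leq16r,\ r/4<t\leq r/2}.
\]
This depends only on $W|_{t>r}$, and it generates the function $u$ on $B(15r)$. Let $\iota_j$ be the following map of the randomness. It reverses the sign of $W$ on $B(16r)\times(0,r]$ and of $g_y,g_y'$ for $y\in B(16r)$, and then subtracts $2w$ from $W$. It is an involution. The transformed field $\iota_jf$ equals $-f$ on $B(15r)$ and equals $f$ outside $B(17r)$.

The image of $\P$ under $\iota_j$ has density
\[
J_j=\exp\big(-2\langle W,w\rangle-2\|w\|_2^2\big),
\]
and $J_j\circ\iota_j=1/J_j$. Hence the measure $\min\{1,J_j\}\,d\P$ is invariant under $\iota_j$.

We say that there is a \emph{pattern} at scale $j$ if both $f$ and $\iota_jf$ satisfy
\[
Z(2r,8r)=Z(24r,30r)=Z(2r,30r)=4.
\]
This event, denoted $\mathcal P_j$, is invariant under $\iota_j$ and is the same for $f^0$ and $f^1$.

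\begin{lemma}\label{l:flip}
On $\mathcal P_j$ we have $G\circ\iota_j=-G$.
\end{lemma}
\begin{proof}
Continue the four crossing arcs of $A(24r,30r)$ inwards. They join up in one of the two planar pairings. Given the field outside $B(24r)$, this pairing determines how all the nodal points on $\partial B(30r)$ are paired through the disc. It therefore determines $F$.

The four crossing arcs of $A(2r,8r)$ are the same curves for $f$ and $\iota_jf$, and have the same pairing inside $B(8r)$. The crossing arcs of $A(2r,30r)$ match them with the four outer arcs. This matching preserves the cyclic order and the side on which the field is positive. Since $\iota_j$ exchanges the sides of the inner arcs only, it rotates the matching by an odd number of steps. So it exchanges the two pairings of the outer arcs, for both $f^0$ and $f^1$. Finally, it does not change $\Xi$.
\end{proof}

Put $a_j=\ind_{\mathcal P_j}\min\{1,J_j\}$. The next lemma, proved in Section~\ref{s:pattern}, says that patterns can be created at bounded cost. Let $U_j=A(3r_j,29r_j)\times(0,r_j/4]$.

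\begin{lemma}\label{l:create}
Given $M$ and $p<1$, there are a constant $C_1$ and events $\G_j\in\F(r_{j-1})$ such that:
\begin{enumerate}
\item $\G_j$ depends only on $I(r_j)$ and the cone at scale $r_j$;
\item $\P(\G_j\,|\,\F(r_j))\geq p$ on $\{Y^*(r_j)\leq M\}$;
\item conditionally on all the randomness except $W|_{U_j}$, we have $\P(\A\cap\G_j)\leq C_1\E[\ind_\A a_j]$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l:cancel}]
For $i>j$, the variable $a_i$ is $\F(r_j)$-measurable, so it is unchanged by $\iota_j$. By Lemma~\ref{l:flip}, $\E[Ga_j\prod_{i>j}(1-a_i)]=0$. Summing over $j$ gives
\[
|\E G|=\Big|\E\Big[G\prod_j(1-a_j)\Big]\Big|\leq\E\Big[\ind_\A\prod_j(1-a_j)\Big].
\]
For $i\neq j$, neither $a_i$ nor $\G_i$ depends on $W|_{U_j}$. Also $(1-a_j)(1+\ind_{\G_j}/C_1)\leq1-a_j+\ind_{\G_j}/C_1$. Applying Lemma~\ref{l:create}(3) for each $j$ in turn therefore yields
\[
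\E\Big[\ind_\A\prod_j(1-a_j)(1+\ind_{\G_j}/C_1)\Big]\leq\P(\A).
\]
By Lemma~\ref{l:scales}, we can choose absolute constants $M$ and $p$ so that at least $n/4$ of the $\G_j$ occur, outside an event of probability $\e^3$. Hence $|\E G|\leq(1+1/C_1)^{-n/4}\P(\A)+\e^3$.
\end{proof}

\section{Existence of the exponent}\label{s:exist}
For $\alpha\in(0,\alpha_0]$ define
\begin{equation}\label{e:eta}
a(N):=\limsup_{\e\to0}\P\big(\Phi_{\e,\infty}\in\Arm(1/N,1)\big),\qquad\eta:=-\limsup_{N\to\infty}\frac{\log a(N)}{\log N},\qquad\beta:=\frac{2\eta}\alpha.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Constants in this proof may depend on $f$. Multiply $f$ by a constant so that $A=A_\alpha$. Then $D=K-K_{1,\infty}$ satisfies $(1+|x|)^{1/2}D\in L^2$. For $|x|\leq R^{1/4}$ we have $K(x)\geq cR^{-\alpha/4}\geq K_{\sqrt R,\infty}(x)$, and for larger $|x|$ we have $K-K_{\sqrt R,\infty}\geq-CR^{-1/2}$. So Lemma~\ref{l:couple} applies to $f$.

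Write $\pi(r,R)=\P(f\in\Arm(r,R))$. By \eqref{e:tv}, Proposition~\ref{p:stable} and scaling,
\begin{equation}\label{e:sandwich}
a(4N)-o(1)\leq\pi(r,Nr)\leq a(N/4)+o(1)\qquad\text{as }r\to\infty,
\end{equation}
locally uniformly in $N>4$. By Proposition~\ref{p:window}, rectangles with sides $R\geq1$ and $3R$ satisfy
\begin{equation}\label{e:mean}
\E[T(Q,f)_-]\leq CR^{-\alpha/2}.
\end{equation}

\underline{Lower bound on $\pi$:} Theorem~\ref{t:rsw} and positive association apply to $f$ itself. They give $\pi(r,R)\geq c(r/R)^C$. Gluing arms with circuits, they also give $\pi(r,N^nr)\geq\prod_{j<n}c\,\pi(N^jr,2N^{j+1}r)$. By \eqref{e:sandwich}, $\liminf_R\log\pi(1,R)/\log R\geq\log(c\,a(8N))/\log N$ for every large $N$. So $\pi(1,R)\geq R^{-\eta-o(1)}$.

\medskip\underline{Upper bound on $\pi$:} For $r\geq1$, let $h_r(x)$ be $r^{\alpha/2}$ times the average of $K(x-\cdot)$ over $B(r)$. It has bounded Cameron--Martin norm and is at least $c\,r^{\alpha/2}(r+|x|)^{-\alpha}$. If $h$ has bounded Cameron--Martin norm, H\"older's inequality gives, for any event $E$,
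\begin{equation}\label{e:cm}
\P(f+h\in E)\leq\P(f\in E)\exp\big(C+C\sqrt{-\log\P(f\in E)}\big).
\end{equation}
Let $E_1$ and $E_2$ be arm events inside $B(r)$ and outside $B(Gr)$ respectively, and let $\tau^2=CG^{-\alpha/2}$. Then $K(x-y)\leq\tau^2h_r(y)h_{Gr}(x)$ whenever $|y|\leq r$ and $|x|\geq Gr$. Take independent copies $f_1,f_2$ of $f$ and independent standard Gaussians $\xi,\xi'$. The pairs
\[
(f+\tau\xi h_r,\ f+\tau\xi'h_{Gr})\qquad\text{and}\qquad(f_1+\tau\xi h_r,\ f_2+\tau\xi h_{Gr})
\]
have the same marginals, and on the relevant regions the second has larger cross-covariances. By Gaussian interpolation, as in \cite{pit82}, the second pair is at least as likely to lie in $E_1\times E_2$. Hence
\[
\tfrac14\P(f\in E_1\cap E_2)\leq\P(f+h_r\in E_1)\,\P(f+h_{Gr}\in E_2)+\P(\tau\xi>1).
\]
Set $v(s)=\sup_{r\geq r_*}\log\pi(r,re^s)$. Taking $G=e^{\sqrt s}$ and using \eqref{e:cm}, we find that
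\[
v(2s+\sqrt s)\leq2v(s)+C\sqrt s
\]
for large $s$, uniformly in $r_*\geq1$. Given $\delta>0$, \eqref{e:eta} and \eqref{e:sandwich} allow us to choose $s_*$ large, and then $r_*$, so that $v(s)\leq-(\eta-\delta)s$ on $[s_*,3s_*]$. Iterating gives $v(s)\leq-(\eta-\delta-Cs_*^{-1/2})s$ for all $s\geq s_*$. So $\pi(1,R)=R^{-\eta+o(1)}$.

\medskip\underline{Conclusion:} Let $\ell=-R^{-\alpha/2}$. Both $\theta(\ell)$ and the one-arm probability are at most $\P(f-2\ell\in\Arm(1,R))$. This is at most $R^{-\eta+o(1)}$, by \eqref{e:cm} with $h=Ch_R$.

Conversely, $f>0$ on $B(1)$ with positive probability, so the one-arm probability is at least $c\,\pi(1,R)$. By \eqref{e:mean} and Theorem~\ref{t:rsw}, the set $\{f\geq\ell\}$ crosses a rectangle of scale $2^jR$ with probability at least $\max\{c,1-C2^{-j\alpha/2}\}$. Boundedly many such crossings for each $j\geq0$ produce a circuit at scale $R$ joined to infinity. Positive association gives $\theta(\ell)\geq c\,\pi(1,CR)$. Thus $\theta(\ell)=R^{-\eta+o(1)}=|\ell|^{\beta+o(1)}$.
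\end{proof}

\section{The height gap}\label{s:gap}
The next result says that, over a bounded number of scales, the wall lies below $-c_0$.

\begin{proposition}\label{p:gap}
There is $c_0>0$ such that the following holds. Let $n$ be large, put $m=n^{1/10}$, and let $\alpha$ and $\e$ be small in terms of $n$. For $x\in[0,n]$ put $X'=x+\Phi_{e^{-n},1}(0)$. Then
\[
\E\big[X'_++c_0;\ \Phi_{\e,1}+x\in\Arm(e^{m-n},e^{-m})\big]\geq x+c_0-n^{-10}.
\]
\end{proposition}

We start on the lattice. When $\alpha=0$ we have $\rho_{0,\infty}=b_0|\xi|^{-2}$ for a constant $b_0$. Fix a constant $\mu$ so large that
\[
\rho_S:=\rho_{0,1}-\frac{b_0}{|\xi|^2+\mu^2}\geq0.
\]
This is possible because $\rho_{0,1}$ is continuous and positive, and $\rho_{1,\infty}$ decays rapidly. Let $S$ be a field with spectral density $\rho_S$. Since $\rho_S=O(|\xi|^{-4})$, it is H\"older continuous of order $1/2$.

Let $\phi$ be an independent massive free field on $\delta\Z^2$. In lattice units, its spectral density is $b_0/(\lambda(\xi)+\mu^2\delta^2)$ on $[-\pi,\pi]^2$, where $\lambda(\xi)=4\sum_i\sin^2(\xi_i/2)$. The associated random walk is killed with probability of order $\delta^2$ at each step.

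\begin{lemma}\label{l:dgff}
Let $0<a<b\leq1/2$. Let $s$ be a deterministic function with oscillation $\omega$ on $B(2b)$ and with $|s(0)|\leq\log(1/\delta)$. Put $\psi=\phi+s$. Let $E$ be the event that a nearest-neighbour path on which $\psi>0$ joins $B(a)$ to the complement of $B(b)$. If $\delta$ is small in terms of $a$, then
\[
\E[\psi(0);E^c]\leq-c_0\,\P(E^c)+C\omega+Cb^2(1+|s(0)|).
\]
\end{lemma}
\begin{proof}
Reveal the vertices outside $B(b)$ that have a neighbour inside. Then repeatedly reveal the neighbours in $B(b)$ of revealed positive vertices. Let $\mathcal K$ record the revealed set and its signs. On $E^c$, let $\mathcal N$ be the vertex boundary of the unrevealed component containing $0$. It consists of negative vertices, is $*$-connected, and surrounds $B(a/2)$. Let $H$ be the hitting distribution of $\mathcal N$ for the killed walk from $0$. Its mass is at least $1-Cb^2$. By the Markov property,
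\[
\E[\psi(0)\,|\,\mathcal K]\leq\sum_{v\in\mathcal N}H(v)\,\E[\psi(v)\,|\,\mathcal K]+\omega+Cb^2|s(0)|.
\]
This settles the case $\omega>1$. For $\omega\leq1$ it suffices to show that $\E[\psi(v)\,|\,\mathcal K]\leq-c_0$ for each $v\in\mathcal N$.

Given $\mathcal K$ and all the other values, $\psi(v)$ is a Gaussian of constant variance conditioned to be negative. Before conditioning, its mean is at most $C+\sum_{u\sim v}\psi(u)_+$. So its conditional mean is at most $-c/(1+\sum_{u\sim v}\psi(u)_+)$. By Jensen's inequality it remains to prove that
\begin{equation}\label{e:repulsion}
\E[\psi(u)_+\,|\,\mathcal K]\leq C\qquad\text{for }u\sim v.
\end{equation}

Conditioning on $\mathcal K$ imposes a one-sided bound at each revealed vertex. Let $\phi^0$ be the free field pinned to $0$ on $\mathcal N$. Let $h_1(y)$ be $s(0)_+$ times the probability that the walk from $y$ is killed before hitting $\mathcal N$. By the FKG lattice condition, raising the constraints raises the field. Hence $\phi+s(0)-1$ is stochastically dominated by $\phi^0+h_1$ conditioned to be non-negative on $B(2b)$.

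Let $\Lambda(y)=\log(2+|y-v|/\delta)\ind_{y\in B(2b)}$. Let $h_2(y)$ be $C_2$ times the expected maximum of $\Lambda$ along the killed walk from $y$, before it hits $\mathcal N$. Off $\mathcal N$, this function is at least $C_2\Lambda$, is superharmonic for the killed walk, and is harmonic outside $B(2b)$. Adding $h_2$ therefore tilts the law by an increasing density. So the field is further dominated by $\phi^0+h_1+h_2$ conditioned to be non-negative on $B(2b)$.

On $B(2b)$ we have $\Var\,\phi^0(y)\leq C\Lambda(y)$. If $C_2$ is large, a union bound shows that the last conditioning has probability at least $1/2$. Hence
\[
\E[\psi(u)_+\,|\,\mathcal K]\leq2+h_1(u)+h_2(u)+2\E|\phi^0(u)|.
\]
By Beurling's estimate, the walk from $u$ reaches distance $t\delta\leq a/8$ before hitting $\mathcal N$ with probability at most $Ct^{-c}$. It follows that $h_2(u)\leq C$ and $h_1(u)\leq1$ for small $\delta$. This proves \eqref{e:repulsion}.
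\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
Write $a=e^{m-n}$, $b=e^{-m}$ and $\Xi=X'_++c_0$. Choose $\e_1$ small in terms of $n$. Below, $o(1)$ denotes an error that tends to $0$ with $\e_1$, uniformly in $x\in[0,n]$.

By Proposition~\ref{p:stable}, for $\e\leq\e_1$ the left side is at least
\[
\E\big[\Xi;\ \Phi_{\e_1,1}+x\in\Arm(a/2,2b)\big]-o(1),
\]
uniformly in $\alpha$. For fixed $\e_1$, the field $\Phi_{\e_1,1}$ converges locally uniformly as $\alpha\to0$. By \eqref{e:tv}, this expectation converges too, uniformly in $x$. We may therefore assume that $\alpha=0$.

Let $\delta=\e_1^2$ and $R=1/\delta$. In lattice units, $\phi+S$ is the restriction to $\Z^2$ of a field on $\R^2$ with spectral density $\rho_{1,R}+\hat D$, where
\[
\hat D=\rho_{0,1}+\frac{b_0\ind_{[-\pi,\pi]^2}}{\lambda(\xi)+\mu^2\delta^2}-\frac{b_0}{|\xi|^2+\mu^2\delta^2}.
\]
Uniformly in $\delta$, this function is bounded and is $O(|\xi|^{-4})$ at infinity. Away from the boundary of the square, its gradient is $O(\min\{|\xi|^{-1},|\xi|^{-4}\})$. Also $\hat D$ converges in $L^1$ as $\delta\to0$. So the corresponding kernel $D$ is uniformly bounded and uniformly small at infinity, while $K_{1,\sqrt R}\geq0$ tends to infinity locally uniformly. Thus $D+K_{1,\sqrt R}\geq-1/2$ for small $\delta$, and Lemma~\ref{l:couple} applies. It couples $\psi:=\phi+S+x$ with $\tilde\psi:=\Phi_{\e_1,1}+g+x$ to within $\e_1^c$ on the lattice points of $B(4)$.

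Let $\Pi$ interpolate lattice values using a smooth, symmetric, product-form partition of unity. We choose it so that, on each lattice edge, the interpolation is a convex combination of the two end values. Then $\Pi g$ is a noise at scale $\e_1$, and $\Pi\Phi_{\e_1,1}$ is within $\e_1^c$ of $\Phi_{\e_1,1}$. Let $E$ and $\tilde E$ be the events of Lemma~\ref{l:dgff} for $\psi$ and $\tilde\psi$, with radii $a/4$ and $4b$. On $\tilde E$ we have $\Pi\tilde\psi\in\Arm(a/3,3b)$. By Proposition~\ref{p:stable} and \eqref{e:tv},
\[
\E\big[\Xi;\ \Phi_{\e_1,1}+x\in\Arm(a/2,2b)\big]\geq\E[\Xi;\tilde E]-o(1)\geq\E[X'+c_0;\tilde E]-o(1).
\]
The difference $\tilde\psi(0)-X'$ is centred and independent of $\tilde E$. Moreover $\P(E\triangle\tilde E)\leq\e_1^c$ by \eqref{e:tv}, and $\Var\,\psi(0)=O(\log(1/\e_1))$. So the right side equals $\E[\psi(0)+c_0;E]-o(1)$.

Finally, $\E\psi(0)=x$. Applying Lemma~\ref{l:dgff} conditionally on $S$ gives
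\[
\E[\psi(0)+c_0;E]\geq x+c_0-Cb^{1/2}-Cb^2(1+x)-o(1).
\]
Since $b=\exp(-n^{1/10})$, the result follows.
\end{proof}

\section{Bounds on the exponent}\label{s:value}
We now prove Theorem~\ref{t:value}. Take $f=\Phi_{\e,\infty}$. All estimates below hold once $\e$ is small compared with the scales involved, and are uniform in such $\e$. Put
\[
X(r):=\Phi_{r,\infty}(0)/\sigma_r.
\]
For $r'<r$,
\begin{equation}\label{e:step}
X(r')=\lambda X(r)+\xi,\qquad Y(r')\leq(r'/r)Y(r)+Y',\qquad\lambda=(r'/r)^{\alpha/2}.
\end{equation}
Here $(\xi,Y')$ is independent of $\F(r)$, and $Y'$ has uniformly Gaussian tails. The variable $\xi$ is a centred Gaussian, with variance tending to $\|k\|_2^2\log(r/r')$ as $\alpha\to0$.

Let $\psi(x)=(1+x_+)^{-1}$ and $\varphi=\psi^3$. Suppose that $\xi$ is a centred Gaussian with variance in a fixed compact subset of $(0,\infty)$, and $\lambda\in[1/2,1]$. Convexity and the Gaussian tail give a constant $x_0$ such that
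\begin{equation}\label{e:convex}
\E\psi(\lambda x+\xi)\geq\psi(x)+c\varphi(x)\qquad\text{for }x\geq x_0.
\end{equation}

\subsection{The lower bound on $\beta$}
Take $r'=r/L$, so that $1-\lambda$ is of order $\alpha$. Let $\delta=C_4\sqrt\alpha$ and
\[
V(x,y):=x_++C_1+C_2(1-\psi(x))+C_3\big(1-e^{-\sqrt\alpha\,x_+}\big)+y\varphi(x),
\]
with constants to be chosen. Write $(x,y)=(X(r),Y(r))$, $V=V(x,y)$ and $V'=V(X(r'),Y(r'))$. Let $E_r$ be the event that $A(4r,8r)$ contains no negative circuit. We claim that
\begin{equation}\label{e:super}
\E[V';E_r\,|\,\F(r)]\leq\lambda^{1-\delta}V.
\end{equation}
All expectations in this subsection are conditional on $\F(r)$ until the last step. Since $L$ is large, $\E[Y(r')\varphi(X(r'))]\leq(y/2+C)\varphi(x)$.

Suppose first that $x\geq x_0$. Choose $C_2$ so that \eqref{e:convex} absorbs all error terms of order $\varphi(x)$. For small $\alpha$,
\[
V-\E V'\geq(1-\lambda)x+cC_3\alpha e^{-\sqrt\alpha x}+\tfrac12y\varphi(x).
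\]
Since $1-\lambda^{1-\delta}\leq(1-\lambda)(1-\delta/2)$, inequality \eqref{e:super} follows if
\[
\tfrac12C_4\sqrt\alpha\,x+cC_3e^{-\sqrt\alpha x}\geq C_1+C_2+C_3\min\{1,\sqrt\alpha\,x\}.
\]
This holds when $C_3$ is large in terms of $C_1$ and $C_2$, and $C_4$ is large in terms of $C_3$.

Suppose next that $x\leq x_0$. For small $\alpha$ we have
\[
\E V'\leq\lambda V+C_5-\tfrac14y\varphi(x_0),
\]
where $C_5$ does not depend on $C_1$ or $C_3$. This proves \eqref{e:super} when $y\geq M:=4C_5/\varphi(x_0)$. When $y\leq M$, the coarse field is at most $(x_0+8M)\sigma_r$ on $A(4r,8r)$. By \eqref{e:circuit}, $E_r$ then fails with probability at least some $c>0$. It does so independently of $(\xi,Y')$, which involves a disjoint part of $W$. As $V'\geq C_1$, it suffices to take $C_1\geq C_5/c$.

Since $E_r\in\F(r')$, we can iterate \eqref{e:super}. This gives $a(N)\leq C_\alpha N^{-\alpha(1-\delta)/2}$, that is, $\beta\geq1-C_4\sqrt\alpha$.

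\subsection{The upper bound on $\beta$}
Let $n$ be a large integer and $m=n^{1/10}$, and let $\alpha$ be small in terms of $n$. Put $r_j=e^{-jn}$, $\F_j=\F(r_j)$, $X_j=X(r_j)$ and $\lambda=e^{-\alpha n/2}$. The \emph{rectangles of scale $r$} are those in $A(4r,30r)$ with sides $r$ and $3r$ and corners in $r\Z^2$. We define three events:
\begin{itemize}
\item $M_j$: $f\in\Arm(e^mr_{j+1},e^{-m}r_j)$;
\item $B_j$: $\{f>0\}$ crosses every rectangle of scale $e^{-t}$, for all integers $t$ with $|t-jn|\leq3m$;
\item $G_j$: $X_j\geq m$ and $Y(r_j)\leq X_j$.
\end{itemize}
The crossings in $B_j$ join the arms in $M_{j-1}$ and $M_j$.

\begin{lemma}\label{l:buffer}
Condition on $\F_j$, suppose that $G_j$ occurs, and write $x=X_j$. Outside an event of probability $\exp(-(n+x)^c)$:
\begin{enumerate}
\item if $X_{j+1}\geq m$, then $G_{j+1}$ and $B_{j+1}$ occur;
\item if $X_{j+1}\leq-m$, then $M_j$ fails;
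\item if $x>n$, then $M_j$ occurs and $X_{j+1}\geq m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling we may take $j=0$. Let $u=m$ if $x\leq n$, and $u=x/4$ otherwise. We use \eqref{e:step}, Proposition~\ref{p:window} and Gaussian tail bounds. Outside an event of the stated probability, the following hold for all $r=e^{-t}$ with $t\in[m,2n]$ an integer:
\begin{itemize}
\item $Y(r)\leq u/200$;
\item $T(Q,\pm f_{\leq r})\geq-u\sigma_r/4$ for all rectangles $Q$ of scale $r$;
\item $|X(r)-X_1|\leq u/4$ if $|t-n|\leq3m$;
\item $X(r)\geq2u$ if $x>n$.
\end{itemize}
The first two give $T(Q,\pm f)\geq\sigma_r(\pm X(r)-u/2)$, and the three statements follow.
\end{proof}

Let $\delta=c_2\sqrt\alpha$ and $\omega(x)=\varphi(x/\sqrt n)$. We use the test function
\[
V(x):=V_1(x)+c_1\big(1+\psi(x/\sqrt n)\big),\qquad V_1(x):=x(1+\alpha x^2)^{-\delta}.
\]
\begin{lemma}\label{l:sub}
There are $c_1,c_2,c_3>0$ and $n$ such that, for small $\alpha$, on $G_j$,
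\[
\E[V(X_{j+1});M_j\cap G_{j+1}\,|\,\F_j]\geq\lambda^{1-\delta}V(X_j)+c_3\,\omega(X_j).
\]
\end{lemma}
\begin{proof}
Write $x=X_j$. All expectations are conditional on $\F_j$.

Suppose first that $m\leq x\leq n$. As $\alpha\to0$ we have $\lambda\to1$ and $V_1(x)\to x$. The resulting errors are eventually below $n^{-10}$, and we suppress them. On $B(e^{-m}r_j)$ the coarse field is at least $\sigma_{r_j}x(1-e^{-m})$. So Proposition~\ref{p:gap} gives
\[
\E[(X_{j+1})_+;M_j]\geq x+c_0\,\P(M_j^c)-n^{-9}.
\]
By Lemma~\ref{l:buffer}, $M_j\setminus G_{j+1}\subset\{|X_{j+1}|<m\}$ up to a negligible event. The latter has probability at most $Cmn^{-1/2}\omega(x)$. The same lemma shows that $\P(M_j^c)\geq\P(X_{j+1}\leq-\sqrt n)-n^{-9}$.

Put $z=x/\sqrt n$ and let $N$ be a centred Gaussian of variance $\|k\|_2^2$. For $c_1<c_0/2$, the left side in the lemma is at least
\[
V(x)+(c_0-2c_1)\P(z+N\leq-1)+c_1\big(\E\psi(z+N)-\psi(z)\big)-Cm^2n^{-1/2}\omega(x)-Cn^{-9}.
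\]
The second and third terms sum to at least $c\,\omega(x)$. For large $z$ this follows from \eqref{e:convex}, and for bounded $z$ it holds once $c_1$ is small. Since $\omega(x)\geq n^{-2}$, the last two terms are negligible for large $n$.

Suppose next that $x>n$. By Lemma~\ref{l:buffer}, removing the events $M_j$ and $G_{j+1}$ costs at most $\exp(-x^c)$, which is negligible compared with $\omega(x)$. We have $|V_1''|\leq Cc_2\alpha$ and
\[
V_1(\lambda x)\geq\lambda V_1(x)\Big(1+\delta(1-\lambda^2)\frac{\alpha x^2}{1+\alpha x^2}\Big)\geq\lambda^{1-\delta}V_1(x)-c_2\alpha n.
\]
Hence $\E V_1(X_{j+1})\geq\lambda^{1-\delta}V_1(x)-Cc_2\alpha n$. By \eqref{e:convex} and $1-\lambda^{1-\delta}\geq\alpha n/5$,
\[
\E\big[(V-V_1)(X_{j+1})\big]\geq\lambda^{1-\delta}(V-V_1)(x)+c_1\alpha n/5+cc_1\omega(x).
\]
Add these bounds and take $c_2$ small in terms of $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:value}]
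It remains to prove the upper bound. Let
\[
S_j=G_0\cap\dots\cap G_j\cap M_0\cap\dots\cap M_{j-1}\cap B_1\cap\dots\cap B_{j-1}\in\F_j,
\]
and put $v_j=\E[V(X_j);S_j]$ and $w_j=\E[\omega(X_j);S_j]$. By Lemma~\ref{l:buffer}(1) at step $j-1$ and the Cauchy--Schwarz inequality,
\[
\E\big[1+|X_{j+1}|;\,S_j\setminus B_j\big]\leq\tfrac12c_3w_{j-1}
\]
for large $n$. Together with Lemma~\ref{l:sub}, this gives
\[
v_1\geq\lambda^{1-\delta}v_0+c_3w_0,\qquad v_{j+1}\geq\lambda^{1-\delta}v_j+c_3w_j-\tfrac12c_3w_{j-1}\quad(j\geq1).
\]
As $\lambda\geq1/2$, it follows by induction that $v_j-c_3w_{j-1}\geq\lambda^{(1-\delta)j}v_0$. Here $v_0>0$ does not depend on $\e$.

Since $V(x)\leq|x|+1$ and $X_j$ has a fixed Gaussian law, H\"older's inequality gives $\P(S_j)\geq c_{p,\alpha}\lambda^{p(1-\delta)j}$ for every $p>1$. On $S_j$ we have $f\in\Arm(e^mr_j,e^{-m})$. By \eqref{e:eta}, $\eta\leq\alpha(1-\delta)/2$, that is, $\beta\leq1-c_2\sqrt\alpha$.
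\end{proof}

\section{Creating a pattern}\label{s:pattern}
In this section we prove Lemma~\ref{l:create}. We fix $j$, write $r=r_j$, and measure distances in units of $r$. Recall that $u=f-f_{\leq r}$. Let $\tilde f_{\leq r}$ be $f_{\leq r}$ after the sign reversal in $\iota_j$, but before $2w$ is subtracted. It has the same law as $f_{\leq r}$.

\subsection{The good event}
We choose small constants $\delta'$, $\delta\ll\delta'$ and $s=c\delta$, and then a large constant $M_1$. Let $\G_j$ be the event that $Y^*(r)\leq M$ and the following three conditions hold.
\begin{enumerate}
\item[(G1)] There are $R_1\in[4,5]$ and $R_2\in[27,28]$ such that
\[
Z(2,R_1-\delta')=Z(2,R_1+\delta'),\qquad Z(R_2-\delta',30)=Z(R_2+\delta',30),
\]
and $Z(y;\delta,\delta')<4$ for all $y\in\partial B(R_1)\cup\partial B(R_2)$.
\item[(G2)] Every rectangle $Q\subset A(3,29)$ with sides $s$ and $3s$ and corners in $s\Z^2$ satisfies $T(Q,F)>-M_1\sigma_r$ for $F=\pm f_{\leq r}$ and $F=\pm\tilde f_{\leq r}$.
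\item[(G3)] Write $w=u(0)w^0+w^1$, where $w^0$ is obtained by replacing $\Psi_t$ with $1$. Then $|\langle W,w^i\rangle|\leq M_1\|w^i\|_2$ for $i=0,1$. The coordinates of the finitely many bumps constructed below are also at most $M_1$ in absolute value.
\end{enumerate}
This event has the required measurability. To estimate its probability, condition on $\F(r)$ and suppose that $Y^*(r)\leq M$. Then $u$ is deterministic with $|\nabla u|\leq(M+1)\sigma_r$, so Proposition~\ref{p:four} applies at scales $b\leq r/(M+1)$.

The function $R\mapsto Z(2,R)$ is non-increasing, and $\E Z(2,3)\leq C_M$. So the set of radii violating the first condition in (G1) has mean measure at most $C_M\delta'$. The same holds for the second condition. By Proposition~\ref{p:four}(2) with $\nu=1/10$, the set of radii violating the third has mean measure at most $C_{M,\delta'}\delta^{1/2}$. Hence (G1) holds with probability close to one. For large $M_1$, so does (G2), by Proposition~\ref{p:window} at scale $s$ and a uniform bound on the intermediate layers. Condition (G3) concerns boundedly many Gaussian variables. This proves parts (1) and (2) of the lemma.

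Now suppose that $\A\cap\G_j$ occurs. The crossings in (G2) contain circuits, and these do not block the nodal arcs. So $|u|\leq C\sigma_r$ on $B(30)$, where from now on constants may depend on all the choices above. Since $\|w^0\|_2\leq C/\sigma_r$ and $\|w^1\|_2\leq C$, condition (G3) gives $J_j\geq c$.

We shall find a bump at scale $s$, from a fixed finite list, whose addition preserves $\A$ and creates $\mathcal P_j$. It will be generated inside $U_j$, so it does not change $J_j$. By (G3), the Cameron--Martin density of this shift is bounded above and below. Part (3) of the lemma then follows by summing over the list.

\subsection{The construction}
Let $\Gamma_1,\dots,\Gamma_4$ be consecutive crossing arcs witnessing $\A$, in anticlockwise order. Let $e_l$ be the sign of $f$ on the anticlockwise side of $\Gamma_l$. Then $e_{l+1}=-e_l$, with indices taken modulo four.

Call the crossing arcs of $A(2,R_1)$ \emph{spokes}, and their endpoints on $\partial B(R_1)$ \emph{tips}. By (G1), any nodal arc that runs from radius $2$ to radius $R_1-\delta'$ continues to radius $R_1+\delta'$ before returning to radius $2$. This has three consequences.
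\begin{enumerate}
\item[(a)] No spoke comes within $\delta$ of the tip $y$ of another spoke. Otherwise their continuations would give $Z(y;\delta,\delta')\geq4$.
\item[(b)] The facing sides of adjacent spokes are joined by a path of constant sign in $A(2,R_1-\delta')$, because no crossing arc of this annulus lies between them.
\item[(c)] The arc $\Gamma_l$, followed outwards until it hits $\partial B(R_1)$, ends with a spoke $\Sigma_l$. Before that spoke it stays in $B(R_1-\delta')$.
\end{enumerate}
Let $\Sigma_l'$ be the spoke immediately before $\Sigma_{l+1}$, which may equal $\Sigma_l$. The anticlockwise sides of both $\Sigma_l$ and $\Sigma_l'$ have sign $e_l$.

The \emph{inner skeleton} $l$ is made of three parts:
\begin{itemize}
\item the radial segments from the tips of $\Sigma_l$ and $\Sigma_l'$ out to radius $6$;
\item the anticlockwise arc of radius $6$ from the first segment to the second;
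\item a curve through $A(6,14)$ from this arc to the point of radius $14$ and argument $l\pi/2$.
\end{itemize}
By (a), the four skeletons can be chosen at mutual distance at least $c\delta$. We define \emph{outer skeletons} in the same way, using the crossing arcs of $A(R_2,30)$ and the radius $26$. The $l$th ends at radius $18$ and argument $l\pi/2+\pi/4$.

Outside $A(14,18)$, let $\psi=e_l$ within distance $20s$ of the two skeletons with index $l$, and $\psi=0$ elsewhere. Inside $A(14,18)$, let $\psi=e_l$ on the two sectors
\[
\{14\leq|y|\leq16,\ |\arg y-l\pi/2|<\pi/4\},\qquad\{16<|y|\leq18,\ 0<\arg y-l\pi/2<\pi/2\}.
\]
Inner sector $l$ borders outer sectors $l$ and $l-1$. After moving the skeletons by less than $s$, we may assume that $\psi$ belongs to a fixed finite list. Let $f'$ be $f$ plus a large constant multiple of the bump of $\psi$ at scale $s$.

For $f'$, the crossings from (G2) within $10s$ of skeleton $l$ have sign $e_l$. They form a connected set that follows the skeleton and surrounds its tips. They continue through inner sector $l$ and outer sector $l$. Inside $B(R_1)$, the field has changed only within $\delta/2$ of the tips that we used, and there it has moved in the direction $e_l$. By (a) and (c), the anticlockwise sides of $\Gamma_l$ and $\Sigma_l'$ keep their sign up to their tips, where they meet these crossings. The same is true outside $B(R_2)$.

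We can now check the required properties.

\medskip\underline{Four arms:} Follow the anticlockwise side of $\Gamma_l$ to its tip, then the crossings along the skeletons and sectors with index $l$, and then the outer part of $\Gamma_l$. This gives four paths of alternating signs. So $f'$ satisfies $\A$, and in particular $Z(2,30)\geq4$.

\medskip\underline{No further arms:} Start on $\Sigma_l$, near radius $2$. Follow its anticlockwise side to its tip, then the crossings along skeleton $l$ to the tip of $\Sigma_l'$. Descend the anticlockwise side of $\Sigma_l'$ and use (b) to reach $\Sigma_{l+1}$. Doing this for each $l$ gives a circuit in $A(2,8)$ on which $f'$ has exactly four zeros. Hence $Z(2,8)\leq4$, and similarly $Z(24,30)\leq4$. These two bounds also hold for $\iota_jf'$, which has the same nodal set in these annuli.

\medskip\underline{After reversal:} The field $\iota_jf'$ is the sum of $\tilde f_{\leq r}$, a function bounded by $C\sigma_r$, and the shift with $\psi$ reversed on $B(16)$. Inner sector $l$ now has the same sign as outer sector $l-1$. The crossings from (G2) for $\tilde f_{\leq r}$ therefore join inner skeleton $l$ to outer skeleton $l-1$. So $Z(2,30)\geq4$ for $\iota_jf'$ as well.

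\medskip Since $Z(2,30)$ is at most each of $Z(2,8)$ and $Z(24,30)$, all three numbers equal four for both $f'$ and $\iota_jf'$. Thus $f'$ has a pattern at scale $j$, which completes the proof of Lemma~\ref{l:create}.\qed

\end{document}
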